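\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\R{\mathbb R}
\newcommand\loc{{\mathrm{loc}}}
\newcommand\A{\mathcal A}
\newcommand\LL{\mathcal L}
\newcommand\M{\mathcal M}
\newcommand\T{\mathcal T}
\newcommand\B{\mathcal B}
\newcommand\jy{\langle y\rangle}

\title[Conformal blow-up profiles for 1D critical NLS]{Characterization of the conformal blow-up profiles for the 1D critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the profiles left by finite energy solutions of the one-dimensional mass critical Schr\"odinger equation that concentrate solitons at finitely many points at the conformal rate. They are exactly the $H^1$ functions vanishing at these points. No smallness, symmetry, decay or flatness is required. For one bubble, the remainder converges strongly in $H^1$. If moreover the profile is $H^2$ on each side of the blow-up point, the phase of the bubble has a logarithmic correction, which is absent only when both one-sided derivatives of the profile vanish there.
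\end{abstract}
\maketitle

\section{Introduction}
We study the focusing quintic equation
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u+|u|^4u=0,\qquad (t,x)\in\R\times\R .
\end{equation}
It is locally well posed in $H^1(\R)$ \cite{Ca}, and its solutions conserve the $L^2$ norm and the energy
\[
E(u)=\frac12\int|\partial_xu|^2-\frac16\int|u|^6 .
\]
The ground state $Q(x)=3^{1/4}(\cosh 2x)^{-1/2}$ solves $Q''-Q+Q^5=0$ and has zero energy. Its pseudo-conformal transform
\[
S(t,x)=|t|^{-\frac12}e^{\frac i{|t|}-\frac{ix^2}{4|t|}}Q\Big(\frac x{|t|}\Big),\qquad t<0,
\]
is, up to symmetries, the only $H^1$ solution of minimal mass that blows up in finite time \cite{Me93}.

Let $x_1,\dots,x_J$ be distinct points. We say that a solution $u\in\mathcal C([t_0,0),H^1)$ \emph{blows up conformally at $x_1,\dots,x_J$ with profile $r_*\in L^2$} if, as $t\uparrow0$,
\begin{equation}\label{def}
u(t)-\sum_{j=1}^J\frac{e^{i\gamma_j(t)}}{\lambda_j(t)^{1/2}}Q\Big(\frac{\cdot-\sigma_j(t)}{\lambda_j(t)}\Big)\to r_*\quad\text{in }L^2,
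\end{equation}
for some real functions $\gamma_j,\lambda_j,\sigma_j$ with $\sigma_j(t)\to x_j$ and $C^{-1}|t|\le\lambda_j(t)\le C|t|$. The following is known about such profiles.
\begin{description}
\item[A necessary condition \cite{MR2,Ra}] For mass slightly above that of $Q$, a blow-up solution outside the log-log regime leaves a profile that belongs to $H^1$ and vanishes at the blow-up point.
\item[Flat profiles \cite{BW,KS,MRS,RSZ}] Bourgain and Wang realized smooth, localized profiles that vanish to high order at the blow-up point. R\"ockner, Su and Zhang treated several points, for small flat profiles and under a condition on the points or on the scales.
\item[A non-flat profile \cite{MN}] Martel and Naumkin realized a small even profile equal to $|x|+i\kappa x^2$ near $0$, for one specific constant $\kappa$. They asked for a description of all possible profiles, and whether their relation between the first two coefficients is needed.
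\end{description}
Our first theorem answers both questions for conformal blow-up.

\begin{theorem}\label{th1}
A function $r_*\in L^2(\R)$ is the profile of a solution blowing up conformally at $x_1,\dots,x_J$ if and only if
\begin{equation}\label{cond}
r_*\in H^1(\R)\qquad\text{and}\qquad r_*(x_1)=\dots=r_*(x_J)=0 .
\end{equation}
More precisely, the following hold.

{\rm(i)} Any such solution satisfies \eqref{cond}, and there exist $\ell_j>0$, $v_j\in\R$ and phases $\gamma_j(t)=\ell_j^{-2}|t|^{-1}+O(|t|^{-1/2})$ such that
\begin{gather}
\Big\|u(t)-\sum_j\frac{e^{i\gamma_j(t)}}{(\ell_j|t|)^{1/2}}Q\Big(\frac{\cdot-x_j-v_jt}{\ell_j|t|}\Big)-r_*\Big\|_{L^2}\lesssim|t|^{\frac12},\label{asym}\\
\lim_{t\uparrow0}t^2\|\partial_xu(t)\|_{L^2}^2=\|Q'\|_{L^2}^2\sum_j\ell_j^{-2}.\label{rate}
\end{gather}

{\rm(ii)} For any $r_*$ satisfying \eqref{cond} and any $\ell_1,\dots,\ell_J>0$, there is a solution satisfying \eqref{asym} and \eqref{rate} with $v_j=0$.
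\end{theorem}

The next two theorems concern one bubble, located at $x_1=0$.

\begin{theorem}\label{th2}
Let $u$ blow up conformally at $0$ with profile $r_*$, and let $\ell,v$ be as in \eqref{asym}. Then
\begin{equation}\label{Eid}
E(u)=E(r_*)+\tfrac18\big(\ell^2\|yQ\|_{L^2}^2+v^2\|Q\|_{L^2}^2\big).
\end{equation}
Moreover, there are $\mathcal C^1$ parameters $\gamma,\lambda,\sigma,b,\beta$ such that, with $y=(x-\sigma)/\lambda$,
\[
u(t)-\lambda^{-\frac12}e^{i(\gamma+\beta y-by^2/4)}Q(y)\to r_*\quad\text{in }H^1(\R)\text{ as }t\uparrow0 .
\]
\end{theorem}

\begin{theorem}\label{th3}
There are universal constants $d_e\ge3$ and $d_o\ge\frac32$ with the following property. Let $r_*\in H^1(\R)\cap H^2(\R\setminus\{0\})$ satisfy $r_*(0)=0$, and set
\[
\Omega=\frac{d_e|r_*'(0^+)-r_*'(0^-)|^2+d_o|r_*'(0^+)+r_*'(0^-)|^2}{\|yQ\|_{L^2}^2}.
\]
Every solution blowing up conformally at $0$ with profile $r_*$ satisfies \eqref{asym} with
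\begin{equation}\label{phase}
\gamma(t)=\frac1{\ell^2|t|}+\frac\Omega{\ell^3}\log\frac1{|t|}+\gamma_0+O(|t|^{\frac1{30}})
\end{equation}
for some $\gamma_0\in\R$. Every pair $\ell>0$, $\gamma_0\in\R$ occurs, with $v=0$. In particular, an $H^1$ solution with $u(t)-S(t)\to r_*$ in $L^2$ exists if and only if $r_*'(0^+)=r_*'(0^-)=0$.
\end{theorem}

\begin{remark}
The constant of \cite{MN} is $\kappa=d_e/2$, and $\Omega>0$ for the profile constructed there. In the arXiv version of \cite{MN}, to which we refer, the main theorem states the convergence $u(t)-S(t)\to r_*$. Theorem~\ref{th3} shows that this statement has to be read with a modulated phase. The discrepancy comes from the last section of \cite{MN}: the bounds $\gamma=s+o(1)$ and $|t+1/s|\lesssim s^{-7/4}$ give $\gamma=|t|^{-1}+O(|t|^{-1/4})$, but not $\gamma=|t|^{-1}+o(1)$. This does not affect the construction itself.
\end{remark}

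\begin{remark}
We do not prove uniqueness, and we do not determine the phase up to $o(1)$ for general $H^1$ profiles. For blow-up with prescribed radiation in other models, see \cite{JLR,KKO}.
\end{remark}

\subsection*{Sketch of the proof}
As in \cite{Me90,RS,MN}, we solve the equation backwards from times $T_n\uparrow0$ and pass to the limit. A general $H^1$ profile has no expansion at the blow-up point, so we build no approximate solution and keep the whole profile in the remainder. Energy conservation bounds the remainder in $H^1$ as long as the excess mass $a$ of each bubble is $O(t^2)$.

In rescaled variables, $a_s$ is a local quadratic form in the remainder, which is too large to be integrated directly. However, this form is the derivative along the linearized flow of another local form $q$. We construct $q$ from the observation of Buslaev and Perelman \cite{BP} that the sign of the linearized operator differs from the free one by a localizing operator (see also \cite[Section 2.6]{CTZ}). The corrected mass $\mu=2a-q$ has a cubic derivative, which we integrate by means of a localized version of the virial estimate of Merle and Rapha\"el \cite{MR1}, with weights as in \cite{KMM}. The same estimates apply to an arbitrary conformal blow-up solution, which gives the converse.

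Theorem~\ref{th2} uses a splitting into incoming and outgoing waves in the spirit of Enss \cite{En}. For Theorem~\ref{th3}, we show that near the bubble the remainder is a threshold solution of the linearized equation; the even one was introduced in \cite{MN}. Such a solution exerts a nonzero mean force on the scale. Its sign follows from a conjugation identity of \cite{CGNT}.

\subsection*{Notation}
We write $f(u)=|u|^4u$, $\Lambda=\frac12+y\partial_y$, $\jy=(1+y^2)^{1/2}$, $\langle g,h\rangle=\Re\int g\bar h$ and $\|g\|=\|g\|_{L^2}$. The real and imaginary parts of $g$ are $g_1$ and $g_2$. For a bilinear form, $q(g)$ means $q(g,g)$. We fix a smooth even cut-off $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$, and we set $\omega(y)=1/\cosh(3y/4)$. For $R\ge2$, let
\[
\|g\|_R^2=\int|g|^2e^{-|y|/R},\quad [g]_R^2=|g(0)|^2+\|g'\|_R^2,\quad [g]^2=|g(0)|^2+\|g'\|^2,
\]
and $\|g\|_\loc=[g]_2$. We use freely the elementary bounds
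\[
|g(y)|\lesssim[g]\jy^{\frac12},\qquad |g(y)|\lesssim\|g\|_\loc e^{|y|/4},\qquad \|g\|_R\lesssim R[g]_R,
\]
and the density of $H^1$ in the space $\{g:[g]<\infty\}$.

\section{Linearization around the soliton}

\subsection{Linearized operator}
Let
\[
L_+=-\partial_y^2+1-5Q^4,\quad L_-=-\partial_y^2+1-Q^4,\quad \LL g=L_+g_1+iL_-g_2,\quad \A=-i\LL .
\]
We recall some facts from \cite{We}. The kernel of $\LL$ is spanned by $Q'$ and $iQ$. There is a smooth even function $\rho$, bounded together with its derivatives by a polynomial times $e^{-|y|}$, such that
\begin{equation}\label{null}
L_+\rho=\tfrac14y^2Q,\quad L_+\Lambda Q=-2Q,\quad L_-(y^2Q)=-4\Lambda Q,\quad L_-(yQ)=-2Q'.
\end{equation}
Moreover,
\begin{equation}\label{prod}
\langle\Lambda Q,Q\rangle=0,\quad \langle\Lambda Q,y^2Q\rangle=-\|yQ\|^2,\quad\langle\rho,Q\rangle=\tfrac18\|yQ\|^2,\quad\langle Q',yQ\rangle\ne0 .
\end{equation}
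The operator $\A$ is nilpotent on $N=\operatorname{span}_\R\{iQ,\Lambda Q,iy^2Q,\rho,Q',iyQ\}$. Set
\[
X=\{g:\ \omega g\in L^2,\ \langle g,ih\rangle=0\text{ for all }h\in N\}.
\]
By \eqref{prod}, there is a projection $\Pi$ onto $X$ along $N$. It commutes with $\A$, and it is bounded for all the above norms, uniformly in $R$. By \cite{We},
\begin{equation}\label{wein}
\langle\LL g,g\rangle\gtrsim\|g\|_{H^1}^2\qquad\text{for }g\in X\cap H^1 .
\end{equation}

For a real weight $\phi$, define
\[
H_\phi(g)=\int\phi'|g'|^2-\tfrac14\phi'''|g|^2+\phi\, Q^3Q'(10g_1^2+2g_2^2),
\]
and let $H$ be this form for $\phi(y)=y$. We use the spectral property, proved in dimension one in \cite{MR1} (see \cite{YRZ} for this formulation): for $g\in H^1$,
\begin{equation}\label{SP}
g_1\perp Q,\,\Lambda Q,\,yQ\quad\text{and}\quad g_2\perp\Lambda Q,\,\Lambda^2Q,\,Q'\quad\Longrightarrow\quad H(g)\gtrsim[g]^2 .
\end{equation}

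\subsection{Local virial estimate}
\begin{lemma}\label{vir}
There exists $R_0$ with the following property. Let $I$ be a compact interval, and let $\xi:I\to X$ solve $\xi_s=\A\xi+F$, with $\jy^{-k}(\xi,F)\in\mathcal C(I,H^1\times L^2)$ for some $k$. Then, for $R\ge R_0$,
\[
\int_I\|\xi\|_\loc^2\,ds\lesssim\sum_{s\in\partial I}\|\xi(s)\|_R[\xi(s)]_R+\int_I\big(R^{-1}[\xi]_R^2+R\|F\|_R^2\big)\,ds .
\]
\end{lemma}

\begin{proof}
Choose real $c_1(s),c_2(s)$ so that $\zeta=\xi-c_1\Lambda Q-ic_2Q$ satisfies $\zeta_1\perp\Lambda Q$ and $\zeta_2\perp\Lambda^2Q$. This is possible since $\langle Q,\Lambda^2Q\rangle=-\|\Lambda Q\|^2$. Then $\zeta$ satisfies the six conditions in \eqref{SP}. Since $\xi=\Pi\zeta$, the norms of $\xi$ and $\zeta$ are comparable. By \eqref{null},
\[
\zeta_s=\A\zeta+F+\alpha_1\Lambda Q+i\alpha_2Q,\qquad|\alpha_1|+|\alpha_2|\lesssim\|\xi\|_\loc+\|F\|_R .
\]
For $\phi\in\mathcal C_c^\infty$ and $D_\phi=\phi\partial_y+\frac12\phi'$, integration by parts (after mollifying in $y$) gives
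\begin{equation}\label{virid}
\frac12\frac d{ds}\langle i\zeta,D_\phi\zeta\rangle=H_\phi(\zeta)+\langle iF,D_\phi\zeta\rangle+\langle i\alpha_1\Lambda Q-\alpha_2Q,D_\phi\zeta\rangle .
\end{equation}
For $R\gg A\gg1$, we take
\[
\psi_A=e^{(1-\jy)/A},\qquad \phi_A=\int_0^y\psi_A^2,\qquad\phi=\phi_A\,\chi(\cdot/R).
\]
Let $g=\psi_A\zeta$. Since $(\log\psi_A)''=-A^{-1}\jy^{-3}$, we have
\[
H_{\phi_A}(\zeta)=H(g)-\frac1{2A}\int\frac{|g|^2}{\jy^3}+\int\Big(\frac{\phi_A}{\psi_A^2}-y\Big)Q^3Q'(10g_1^2+2g_2^2).
\]
The last two terms are $O(A^{-1}[g]^2)$, and $g$ satisfies the conditions in \eqref{SP} up to $O(A^{-1}[g])$. Hence $H_{\phi_A}(\zeta)\gtrsim[g]^2\gtrsim\|\zeta\|_\loc^2$, uniformly for large $A$.

Since $\langle\zeta,i\Lambda^2Q\rangle=\langle\zeta,\Lambda Q\rangle=0$, the last term in \eqref{virid} equals
\[
-\langle(D_\phi-\Lambda)(i\alpha_1\Lambda Q-\alpha_2Q),\zeta\rangle=O\big(A^{-1}(\|\zeta\|_\loc^2+\|F\|_R^2)\big).
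\]
We now fix $A$ large. For large $R$, the function $\phi-\phi_A$ vanishes on $[-R,R]$, and $|(\phi-\phi_A)^{(k)}|\lesssim R^{-k}e^{-|y|/R}$ for $k=1,3$. Thus $|H_\phi(\zeta)-H_{\phi_A}(\zeta)|\lesssim R^{-1}[\zeta]_R^2$. Finally, $D_\phi\zeta$ is supported in $[-2R,2R]$ and $\|D_\phi\zeta\|\lesssim[\zeta]_R$. It remains to integrate \eqref{virid} over $I$.
\end{proof}

\subsection{A normal form for the mass}
\begin{lemma}\label{nf}
There is a real symmetric bilinear form $q$ on $\{g:\omega g\in L^2\}$, invariant under $y\mapsto-y$, with $q(g,h)=q(\Pi g,\Pi h)$ and the following properties.
\begin{enumerate}
\item[(i)] $|q(g,h)|\lesssim\|\omega g\|\,\|\omega h\|_{H^{-1}}$.
\item[(ii)] If $\xi\in X$ and $\omega\xi\in H^1$, then $q(\xi,\A\xi)=-4\int Q^4\xi_1\xi_2$.
\item[(iii)] If $\xi\in X$ is smooth, all its derivatives grow at most polynomially, and $\A^2\xi=-\xi$, then $q(\xi)=\langle\LL\xi-\xi,\xi\rangle$.
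\item[(iv)] Let $p(\xi)=q(\xi)+\int Q^4(5\xi_1^2+\xi_2^2)$. There are $c,C>0$ such that, for all $\xi\in X$ and all $g$ with $[g]<\infty$,
\begin{equation}\label{coer}
\|g'\|^2-p(\xi)\ge c[g]^2-C\|\omega(g-\xi)\|^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{wein}, $X^1=X\cap H^1$ is a Hilbert space for $(g,h)_E=\langle\LL g,h\rangle$, and $\A$ is skew-symmetric on it. Write $\A=\A_0+\mathcal V$ with $\A_0=-i(1-\partial_y^2)$. The map $\A:H^3\to H^1$ is Fredholm of index $0$ and its kernel lies in $N$. So it is a bijection from $X\cap H^3$ onto $X^1$, and $\A$ is skew-adjoint on $X^1$ with bounded inverse.

For $\tau\in\R$, let $G=(\tau-\A)^{-1}\Pi$ and $G_0=(\tau-\A_0)^{-1}$. The operators $G$ are uniformly bounded on $H^1$. By the spectral theorem, in the strong sense on $X^1$,
\begin{equation}\label{sign}
\frac1\pi\int_{-T}^TG\,d\tau\to\A|\A|^{-1},\qquad\frac1\pi\int_{-T}^TG_0\,d\tau\to-i\qquad(T\to\infty),
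\end{equation}
where $|\A|=(-\A^2)^{1/2}$. The resolvent identities $G=G_0\Pi+G_0\mathcal VG=\Pi G_0+G\mathcal VG_0$ give
\begin{equation}\label{res}
G=G_0+G_0BG_0\quad\text{on }X^1,\qquad B=\mathcal V\Pi+\mathcal VG\mathcal V .
\end{equation}
Since $\mathcal V=O(e^{-4|y|})$, we have $\|\omega^{-1}Bg\|_{H^1}\lesssim\|\omega g\|_{H^1}$. The operator $G_0$ is the convolution with $-ie^{-z|y|}/(2z)$, where $z=\sqrt{1-i\tau}$ satisfies $\Re z\ge1$ and $\Re z\sim\langle\tau\rangle^{1/2}$. Hence, with either weight $\omega^{\pm1}$, its norm is $O(\langle\tau\rangle^{-1/2})$ from $L^2$ to $H^1$ and $O(\langle\tau\rangle^{-1})$ on $H^1$. Therefore
\[
\mathcal K=\frac1\pi\int_\R G_0BG_0\,d\tau\qquad\text{satisfies}\qquad\|\omega^{-1}\mathcal Kg\|_{H^1}\lesssim\|\omega g\|.
\]
We define $q(g,h)=\langle i\mathcal K\Pi g,\Pi h\rangle$. Then (i) and the invariance under reflection hold. By \eqref{sign} and \eqref{res}, $\mathcal K=\A|\A|^{-1}+i$ on $X^1$, so
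\begin{equation}\label{E0}
\langle g,h\rangle+q(g,h)=(|\A|^{-1}g,h)_E\qquad\text{for }g,h\in X^1 .
\end{equation}
The right side is symmetric and vanishes for $h=\A g$. As $\langle\xi,\A\xi\rangle=4\int Q^4\xi_1\xi_2$, the symmetry of $q$ and (ii) follow by density.

Also by density, $(G_0+G_0BG_0)(\tau-\A)h=h$ for all $h\in X$ with $\omega h\in H^2$. For $\xi$ as in (iii), we take $h=(\tau+\A)\xi/(1+\tau^2)$, so that $(\tau-\A)h=\xi$. Integrating over $|\tau|\le T$ and letting $T\to\infty$ in $\mathcal S'$, we find $\mathcal K\xi=(\A+i)\xi$. This proves (iii).

We turn to (iv). Let $\xi(s)=e^{s\A}\xi_0$ with $\xi_0\in X^1$. By \eqref{E0},
\[
\mathcal G=\|\xi_y\|^2-p(\xi)=\big((1-|\A|^{-1})\xi,\xi\big)_E
\]
does not depend on $s$. Moreover, $[\xi]^2\le\mathcal G+C\|\xi\|_\loc^2$. Set $P(T)=\int_{-T}^T[\xi]^2ds$. Lemma~\ref{vir}, with a fixed large $R$, yields $P\le4T\mathcal G+C_1P'$. Since $P$ grows at most linearly, multiplying by $e^{-T/C_1}$ and integrating over $[1,\infty)$ gives $P(1)\lesssim\mathcal G$. As $\big|\frac d{ds}\|\omega\xi\|^2\big|\lesssim[\xi]^2$, we obtain $\|\omega\xi_0\|^2\lesssim\mathcal G$, and then $[\xi_0]^2\lesssim\mathcal G$.

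By density, this inequality applies to $\xi_0=\Pi g$ whenever $[g]<\infty$. Finally, $[g-\Pi g]+\|\omega(\Pi g-\xi)\|\lesssim\|\omega(g-\xi)\|$, and \eqref{coer} follows from Young's inequality.
\end{proof}

\subsection{Linearized system at the threshold}
We set
\[
\B(g)=q(g)+\int Q^3\Lambda Q\,(10g_1^2+2g_2^2).
\]
The next lemma is proved in the Appendix. It is needed only for Theorem~\ref{th3}.

\begin{lemma}\label{edge}
The system $L_+\varphi=\psi$, $L_-\psi=\varphi$ has a real even solution $(\varphi_e,\psi_e)$ and a real odd solution $(\varphi_o,\psi_o)$ such that, for each of them,
\[
\varphi(y)=y-d+O(e^{-y}),\qquad\psi(y)=y-d+O(e^{-y})\qquad\text{as }y\to+\infty,
\]
and these expansions can be differentiated. Moreover, $\varphi,i\psi\in X$ and $\B(\varphi)+\B(i\psi)=2d$. The constants satisfy $d_e\ge3$ and $d_o\ge\frac32$.
\end{lemma}

\section{Modulation around the solitons}

\subsection{Decomposition}\label{S:dec}
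For $\Gamma=(\gamma,\lambda,\sigma,b,\beta)$, let
\[
\T_\Gamma g(x)=\lambda^{-\frac12}e^{i(\gamma+\theta(y))}g(y),\qquad y=\frac{x-\sigma}\lambda,\qquad\theta=\beta y-\frac{by^2}4 .
\]
We decompose an $H^1$ solution in two ways,
\[
u=\sum_jU_j+w,\quad U_j=\T_{\Gamma_j}Q,\qquad\text{and}\qquad u=\T_{\Gamma_j}(Q+\eta^{(j)}).
\]
We omit the index $j$ when a single bubble is involved. We require that
\begin{equation}\label{orth}
\langle\eta,yQ\rangle=\langle\eta,y^2Q\rangle=\langle\eta,iQ'\rangle=\langle\eta,i\Lambda Q\rangle=\langle\eta,i\rho\rangle=0 .
\end{equation}
Suppose that $\|\omega(\T_{\Gamma^0}^{-1}u-Q)\|=\epsilon$ is small for some $\Gamma^0$ with $|b^0|+|\beta^0|\le1$. By \eqref{prod} and the implicit function theorem, there is a locally unique $\Gamma$ satisfying \eqref{orth}, and
\[
|\gamma-\gamma^0|+|\log(\lambda/\lambda^0)|+|\sigma-\sigma^0|/\lambda^0+|b-b^0|+|\beta-\beta^0|\lesssim\epsilon .
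\]
Since $u\in\mathcal C^1_tH^{-1}$, the parameters are $\mathcal C^1$ in time. Define
\[
\xi=\Pi\eta,\qquad a=\langle\eta,Q\rangle,\qquad\mu=2a-q(\eta).
\]
By \eqref{orth}, $\eta-\xi$ is $a$ times a fixed element of $N$. We measure the decomposition by
\[
Z(t)^2=1+\|w_x\|^2+t^{-2}\sum_j\big(b_j^2+\beta_j^2+|\mu_j|+|t|\,|w(t,\sigma_j)|^2\big).
\]
Fix $C_0\ge1$ and disjoint intervals $I_j=[x_j-\varrho,x_j+\varrho]$. We call the decomposition \emph{admissible} at time $t$ if
\[
C_0^{-1}|t|\le\lambda_j\le C_0|t|,\qquad|\sigma_j-x_j|\le\varrho/2,\qquad\|w\|\le C_0,\qquad|t|Z(t)\le\nu_0,
\]
where $\nu_0$ is small in terms of $C_0$ and $\varrho$. Implicit constants may depend on $C_0$, $\varrho$ and $J$.

Consider an admissible decomposition, with $|t|Z\le\nu\le\nu_0$. The function $\varepsilon=\T_\Gamma^{-1}w$ is bounded, and
\[
|\varepsilon|\lesssim\nu\jy^{\frac12},\qquad|\varepsilon_y|\lesssim\lambda^{\frac32}|w_x(\sigma+\lambda y)|+\nu\jy|\varepsilon| .
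\]
The difference $\eta-\varepsilon$ consists of the other bubbles. It is bounded, and together with its derivative it is $O(|t|^k\jy^{k+1})$ for every $k$. Consequently, $\eta$ is bounded and, for $2\le R\le\nu^{-1/2}$,
\begin{equation}\label{bds}
[\eta]_R\lesssim\nu,\qquad\|\jy^2\eta\|_R+\|\jy\eta_y\|_R\lesssim\nu R^3,\qquad\|\eta^5\|_R\lesssim\nu^5R^3 .
\end{equation}
We also have
\[
|a|\lesssim\vartheta\lesssim\nu^2,\qquad\text{where}\quad\vartheta=|\mu|+\|\eta\|_\loc^2 .
\]

\subsection{Modulation equations}
Let $ds=dt/\lambda^2$, and define $m=(m_\gamma,m_\lambda,m_\sigma,m_b,m_\beta)$ by
\begin{equation}\label{par}
\begin{gathered}
\lambda_t=\frac{m_\lambda-b}\lambda,\qquad\sigma_t=\frac{2\beta+m_\sigma}\lambda,\qquad\gamma_t=\frac{1+\beta^2+m_\gamma+\beta m_\sigma}{\lambda^2},\\
\Big(\frac b\lambda\Big)_t=\frac{m_b+bm_\lambda}{\lambda^3},\qquad\Big(\frac\beta\lambda\Big)_t=\frac{m_\beta-bm_\sigma/2}{\lambda^3}.
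\end{gathered}
\end{equation}
A direct computation turns \eqref{nls} into
\begin{equation}\label{eta}
\eta_s=\A\eta+i\mathcal R+\M(Q+\eta),\qquad\M=m_\lambda\Lambda+m_\sigma\partial_y-i\big(m_\gamma+m_\beta y-\tfrac14m_by^2\big),
\end{equation}
where $\mathcal R=f(Q+\eta)-f(Q)-f'(Q)\eta$ satisfies
\[
\mathcal R=Q^3(10\eta_1^2+2\eta_2^2+4i\eta_1\eta_2)+O(|\eta|^3),\qquad|\mathcal R|\lesssim Q^3|\eta|^2+|\eta|^5 .
\]

\begin{lemma}\label{mod}
For an admissible decomposition,
\[
|m|\lesssim\vartheta,\qquad\big|\tfrac14\|yQ\|^2m_b-\mu-\B(\eta)\big|+|\mu_s|\lesssim\vartheta\|\eta\|_\loc .
\]
\end{lemma}

\begin{proof}
We differentiate \eqref{orth}. By \eqref{null} and \eqref{orth}, the term $\A\eta$ contributes only to the condition involving $i\Lambda Q$, where it gives $2a$. By \eqref{prod}, the terms coming from $\M Q$ form an invertible linear system for $m$. The other terms are $O(\|\eta\|_\loc^2+|m|\,\|\eta\|_\loc)$. Hence $|m|\lesssim\vartheta$. The condition involving $i\Lambda Q$ reads
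\[
\tfrac14\|yQ\|^2m_b=2a+\langle\mathcal R,\Lambda Q\rangle+O(|m|\,\|\eta\|_\loc),
\]
which gives the estimate on $m_b$.

Since $\langle\A\eta,Q\rangle=\langle\M Q,Q\rangle=0$, we have
\[
a_s=-4\int Q^4\eta_1\eta_2+O(\vartheta\|\eta\|_\loc).
\]
On the other hand, $\M Q\in N$ and $\|\omega\mathcal R\|+\|\omega\M\eta\|\lesssim\vartheta$. So Lemma~\ref{nf}(i) and (ii) give
\[
\frac d{ds}q(\eta)=2q(\xi,\A\xi)+O(\vartheta\|\eta\|_\loc)=-8\int Q^4\eta_1\eta_2+O(\vartheta\|\eta\|_\loc).
\]
The quadratic terms cancel in $\mu_s$.
\end{proof}

\begin{lemma}\label{dec}
Let the decomposition be admissible on an interval $I\subset[-2\tau,-\tau]$, with $|t|Z\le\nu\le\nu_0$ on $I$ and $|I|\le L\tau^2/\nu$. Then, with constants depending on $L$,
\[
\int_I\|\eta\|_\loc^2\,ds\lesssim\nu^{\frac32},\qquad\int_I|\mu_s|\,ds\lesssim\nu^{\frac94}.
\]
\end{lemma}

\begin{proof}
In the variable $s$, the length of $I$ is $O(\nu^{-1})$. By \eqref{eta},
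\begin{equation}\label{xi}
\xi_s=\A\xi+F,\qquad F=\Pi(i\mathcal R+\M\eta).
\end{equation}
By \eqref{bds} and $|m|\lesssim\nu^2$,
\begin{equation}\label{F}
\|F\|_R\lesssim\nu^2+\nu^3R^3\qquad\text{for }2\le R\le\nu^{-\frac12}.
\end{equation}
Lemma~\ref{vir} with $R=\nu^{-1/2}$ gives $\int_I\|\xi\|_\loc^2ds\lesssim\nu^{3/2}$. The first bound follows since $\|\eta-\xi\|_\loc\lesssim\nu^2$. The second follows from $|\mu_s|\lesssim\nu^2\|\eta\|_\loc$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Energy and uniform estimates}

\subsection{Expansion of the energy}
The energy of a bubble is
\[
e_j=E(U_j)=\tfrac18\|yQ\|^2(b_j/\lambda_j)^2+\tfrac12\|Q\|^2(\beta_j/\lambda_j)^2 .
\]

\begin{lemma}\label{ener}
For an admissible decomposition,
\begin{gather}
2E(u)=2E(w)+\sum_j\Big(2e_j-\frac{\mu_j+p(\xi^{(j)})}{\lambda_j^2}\Big)+O(|t|Z^3),\label{Eexp}\\
Z^2\lesssim1+|E(u)|+\int|w|^6+t^{-2}\sum_j|\mu_j| .\label{Zb}
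\end{gather}
\end{lemma}

\begin{proof}
Let $\nu=|t|Z$. We expand $E(\sum_jU_j+w)$. Terms containing two different bubbles are exponentially small in $1/|t|$. By \eqref{orth}, the term that is linear in $w$ and attached to one bubble is
\[
\lambda^{-2}\langle-Q-2i\beta Q'+ib\Lambda Q+\theta_y^2Q,\varepsilon\rangle=\lambda^{-2}\big(-a+O(\nu^3)\big).
\]
The remaining interaction of this bubble with $w$ is
\[
-\frac1{2\lambda^2}\int\Big(Q^4(5\varepsilon_1^2+\varepsilon_2^2)+O(Q|\varepsilon|^3)\Big)=-\frac1{2\lambda^2}\Big(\int Q^4(5\xi_1^2+\xi_2^2)+O(\nu^3)\Big).
\]
Since $2a=\mu+q(\xi)$, this proves \eqref{Eexp}.

Next, let $g(y)=\lambda_j^{1/2}e^{-i\gamma_j}w(\sigma_j+\lambda_jy)$ when $\sigma_j+\lambda_jy\in I_j$, and extend $g$ continuously by constants. Then $\|\omega(g-\xi^{(j)})\|\lesssim\nu^2$, and \eqref{coer} gives
\[
\int_{I_j}|w_x|^2-\frac{p(\xi^{(j)})}{\lambda_j^2}\ge c\int_{I_j}|w_x|^2+c\,\frac{|w(\sigma_j)|^2}{\lambda_j}-C\nu^2Z^2 .
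\]
We insert these bounds in \eqref{Eexp} and absorb the errors, which are $O(\nu_0Z^2)$.
\end{proof}

\subsection{Uniform estimates}
Let $t_0<T\le0$ and $I=[t_0,T]\setminus\{0\}$. We say that $u$ is \emph{$K$-controlled on $I$} if its decomposition is admissible on $I$, with $Z\le K$, and
\[
|\mu_j(T)|\le T^4,\qquad|\sigma_j(T)-x_j|\le|T| .
\]
When $T=0$, values at $T$ are understood as limits, and we also require that $w(t)$ has a limit in $L^2$. For controlled solutions, we always take $|t_0|$ small in terms of $K$. Constants may then depend on $K$, but not on $u$ or $T$. Set
\[
Y(t)=\sum_j\int_t^T|t'|^{-3}\|\eta^{(j)}\|_\loc^2\,dt'.
\]

\begin{proposition}\label{unif}
Let $u$ be $K$-controlled on $I$.
\begin{enumerate}
\item[(i)] We have $Y\lesssim|t|^{1/2}$ and $|\sigma_j-x_j|\lesssim|t|$.
\item[(ii)] Suppose that $Y\lesssim|t|^\delta$ and $\|\eta^{(j)}\|_\loc\lesssim|t|^{1+\alpha}$ on $I$, where $0<\delta\le1$ and $0\le\alpha\le1$. Then $|\mu_j|\lesssim|t|^{2+\alpha+\delta}$, and the total variations of $b_j/\lambda_j$ and $\beta_j/\lambda_j$ between $t$ and $T$ are $O(|t|^\delta)$.
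\item[(iii)] Let $r$ satisfy \eqref{cond} and $\|r\|_{H^1}\le K$. Set
\[
D(t)^2=\|w(t)-r\|_{H^1}^2+|t|^{-1}\sum_j|w(t,x_j)|^2 .
\]
Then $D\lesssim1$ and $\|w(t)-r\|^2\lesssim|t|D(t)+\|w(T)-r\|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), we apply Lemma~\ref{dec} with $\nu=2K\tau$ on each dyadic interval and sum. The bound on $\sigma_j$ follows from \eqref{par}.

The same dyadic estimate gives $\int_I\|\eta\|_\loc\,ds\lesssim1$. Hence Lemma~\ref{mod} and Gronwall's lemma yield
\[
|\mu(t)|\lesssim T^4+\int_t^T\|\eta\|_\loc^3\,\frac{dt'}{t'^2}\lesssim T^4+|t|^{2+\alpha}Y(t).
\]
Therefore $\int_t^T|m|\,|t'|^{-3}dt'\lesssim|t|^\delta$, and (ii) follows from \eqref{par}.

For (iii), the bound $D\lesssim1$ follows from (i) and $Z\le K$. Fix $t$, and set
\[
\tilde w=w(t)-r,\qquad h=\tilde w\Big(1-\sum_j\chi\big(|t|^{-\frac12}(x-x_j)\big)\Big).
\]
We have $|\tilde w|\lesssim|t|^{1/4}D$ when $|x-x_j|\le2|t|^{1/2}$. Thus $\|h\|_{H^1}\lesssim D$ and $\langle\tilde w,\tilde w-h\rangle\lesssim|t|D^2$. At times $t'\ge t$, all the terms of the equation of $w$ that contain a bubble are exponentially small on the support of $h$. So $|\frac d{dt'}\langle w(t'),h\rangle|\lesssim\|h\|_{H^1}$, and
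\[
\langle\tilde w,h\rangle\lesssim|t|D+\|w(T)-r\|\,\|\tilde w\| .
\]
Adding the two bounds proves (iii).
\end{proof}

Part (ii) always applies with $\delta=\frac12$ and $\alpha=0$. By \eqref{par}, a controlled solution therefore satisfies
\begin{equation}\label{laws}
\begin{gathered}
|\mu|\lesssim|t|^{\frac52},\qquad\gamma_t=\lambda^{-2}+O(1),\\
\lambda_t=-\frac b\lambda(T)+O(|t|^{\frac12}),\qquad\sigma_t=2\,\frac\beta\lambda(T)+O(|t|^{\frac12}).
\end{gathered}
\end{equation}

\section{Proof of Theorem \ref{th1}}

\subsection{Conformal blow-up solutions are controlled}\label{S:nec}
Assume \eqref{def}. Denote the bubbles in \eqref{def} by $U_j^0$, and let $w^0=u-\sum_jU_j^0$. We approximate $r_*$ in $L^2$ by a test function and apply the Gagliardo--Nirenberg inequality to the difference between $w^0$ and this function. For every $\epsilon>0$ and $t$ close to $0$, this gives
\begin{equation}\label{GN}
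\int|w^0|^6\le\epsilon\|w^0_x\|^2+C_\epsilon .
\end{equation}
Energy conservation then gives $|t|\,\|w^0_x\|\lesssim1$, and so $t^2\int|w^0|^6\to0$. At the scale of each bubble, $w^0$ tends weakly to $0$ in $H^1$. As $E(Q)=0$, it follows that $2t^2E(u)=t^2\|w^0_x\|^2+o(1)$. Hence $|t|\,\|w^0_x\|\to0$.

We can thus use the decomposition of Section~\ref{S:dec} near $t=0$. It satisfies $w\to r_*$ in $L^2$ and $|t|Z\to0$, so it is admissible for a suitable $C_0$. Since \eqref{GN} also holds for $w$, \eqref{Zb} gives
\begin{equation}\label{ZM}
t^2Z^2\lesssim t^2+M(t),\qquad M=\max_j|\mu_j| .
\end{equation}

We claim that $M\lesssim t^2$. Otherwise, there are $t_n\uparrow0$ such that $\nu_n=M(t_n)^{1/2}$ satisfies $\nu_n/|t_n|\to\infty$. Note that $\nu_n\to0$. Fix $L>0$ and set $h_n=Lt_n^2/\nu_n=o(|t_n|)$. As long as $M\le2\nu_n^2$ in $[t_n,t_n+2h_n]$, \eqref{ZM} gives $|t|Z\lesssim\nu_n$, and Lemma~\ref{dec} gives
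\[
\mu_j(t)=\mu_j(t_n)+O(\nu_n^{9/4}).
\]
By continuity, these bounds hold on the whole interval for large $n$.

Consider a bubble with $|\mu(t_n)|=\nu_n^2$. By \eqref{par} and Lemmas~\ref{mod} and~\ref{dec}, for $t\in[t_n,t_n+h_n]$,
\[
\frac b\lambda(t+h_n)-\frac b\lambda(t)=\frac{4\mu(t_n)}{\|yQ\|^2}\int_t^{t+h_n}\frac{dt'}{\lambda^3}+o\Big(\frac{\nu_n}{|t_n|}\Big).
\]
This quantity has a fixed sign, and its modulus is at least $cL\nu_n/|t_n|$, with $c>0$ independent of $L$. We integrate it in $t$, using $\lambda_t=-b/\lambda+O(\nu_n^2/|t_n|)$, and obtain
\[
|\lambda(t_n+2h_n)-2\lambda(t_n+h_n)+\lambda(t_n)|\ge cL^2|t_n|-o(|t_n|).
\]
The left side is at most $4C_0|t_n|$. This is a contradiction for large $L$, and the claim is proved.

Thus $u$ is $K$-controlled on some interval $[t_0,0)$. In particular, $w$ is bounded in $H^1$. So $r_*\in H^1$, $w\to r_*$ uniformly, and $r_*(x_j)=\lim w(t,\sigma_j)=0$. Let $\ell_j=\lim b_j/\lambda_j$ and $v_j=2\lim\beta_j/\lambda_j$. Integrating \eqref{laws}, we get
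\[
\lambda_j=\ell_j|t|+O(|t|^{\frac32}),\qquad\sigma_j=x_j+v_jt+O(|t|^{\frac32}).
\]
Hence $\ell_j>0$ and $\gamma_j=\ell_j^{-2}|t|^{-1}+O(|t|^{-1/2})$. Together with Proposition~\ref{unif}(iii), this gives \eqref{asym} and \eqref{rate}. Part (i) is proved.

\subsection{Construction of a sequence of solutions}\label{S:con}
Let $r_*$ satisfy \eqref{cond}, and let $T_n=-1/n$. Set
\[
r_n=r_*\Big(1-\sum_j\chi\big(|T_n|^{-\frac23}(x-x_j)\big)\Big).
\]
By \eqref{cond}, $r_n$ is bounded in $H^1$ and $\|r_n-r_*\|\lesssim|T_n|^{2/3}$. Choose parameters $\Gamma_j^n$ with any phases and with
\begin{equation}\label{data}
\sigma=x_j,\qquad\beta=0,\qquad\lambda=\ell_j|T_n|+O(T_n^2),\qquad b/\lambda=\ell_j+O(T_n).
\end{equation}
Let $u_n$ be the solution with $u_n(T_n)=\sum_j\T_{\Gamma_j^n}Q+r_n$. For these data, $\|\omega\eta^{(j)}\|=O(|T_n|^k)$ for every $k$. So imposing \eqref{orth} changes the parameters, and the remainder in $H^1$, by $O(|T_n|^k)$ only. In particular, $E(u_n)$ and $Z(T_n)$ are bounded, and $|\mu_j(T_n)|\le T_n^4$ for large $n$.

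Fix $C_0\ge\|r_*\|+2\max_j(\ell_j+\ell_j^{-1})$ and $K\ge\|r_*\|_{H^1}$. Suppose that $u_n$ is $K$-controlled on $[t_*,T_n]$, with $t_*\ge t_0$. By \eqref{laws} and Proposition~\ref{unif}(iii), on this interval,
\begin{equation}\label{boot}
\frac{|\lambda_j-\ell_j|t||+|\sigma_j-x_j|}{|t|}+\frac{|\mu_j|}{t^2}+\|w-r_*\|\le C_K|t|^{\frac12}.
\end{equation}
It follows that $\int|w|^6\le\int|r_*|^6+C_K|t|^{1/2}$. Hence \eqref{Zb} gives
\[
Z^2\le C\Big(1+\sup_n|E(u_n)|+\int|r_*|^6+C_K|t|^{\frac12}\Big),
\]
where $C$ does not depend on $K$. We choose $K$ large, and then $|t_0|$ small. All the bounds that define control are then strictly improved. By continuity, $u_n$ exists and is $K$-controlled on $[t_0,T_n]$ for all large $n$.

\subsection{Compactness argument}\label{S:comp}
The sequence $(u_n)$ is bounded in $H^1$, and $(\partial_tu_n)$ is bounded in $H^{-1}$, on compact subintervals of $[t_0,0)$. So a subsequence converges locally uniformly, and weakly in $H^1$ at each time, to a solution $u\in L^\infty_\loc([t_0,0),H^1)$ of \eqref{nls}. By uniqueness in this class \cite{Ca}, $u\in\mathcal C([t_0,0),H^1)$.

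For each fixed $t$, the parameters converge along a further subsequence, the phases being taken modulo $2\pi$. By \eqref{boot}, the bound $|b_j|+|\beta_j|\le K|t|$ and weak lower semicontinuity, $u$ satisfies \eqref{asym} with $v_j=0$. Then \eqref{rate} follows from Section~\ref{S:nec}. This proves part (ii). \qed

\section{Proof of Theorem \ref{th2}}
From now on, $J=1$ and $x_1=0$. We first record an inequality that holds for any controlled solution. Let $r$ and $D$ be as in Proposition~\ref{unif}(iii), and let $\tilde w=w-r$. By \eqref{Eexp},
\[
2\big(E(u)-E(r)-e\big)=\|\tilde w_x\|^2-\lambda^{-2}p(\xi)+2\langle r',\tilde w_x\rangle+O\big(\|\tilde w\|+t^{-2}|\mu|+|t|\big).
\]
We apply \eqref{coer} to $g=\lambda^{1/2}e^{-i\gamma}\tilde w(\sigma+\lambda y)$, for which $\|\omega(g-\xi)\|\lesssim t^2+\lambda^{1/2}\|\omega\,r(\sigma+\lambda\,\cdot)\|$. Since $|\sigma|\lesssim|t|$, we obtain
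\begin{equation}\label{D}
D^2\lesssim|E(u)-E(r)-e|+|\langle r',\tilde w_x\rangle|+\|\tilde w\|+\frac{|\mu|}{t^2}+|t|+\frac{\|\omega\,r(\sigma+\lambda\,\cdot)\|^2}{|t|}.
\end{equation}
The last term is $o(1)$ because $r(x)=o(|x|^{1/2})$ at $0$. It is $O(|t|)$ if $r$ is Lipschitz.

Now let $u$ be as in Theorem~\ref{th2}. It is controlled on some interval $[t_0,0)$. It suffices to find times $t_n\uparrow0$ such that
\begin{equation}\label{seq}
\|w(t_n)-r_*\|_{H^1}+|t_n|^{-1}\|\eta(t_n)\|_\loc\to0 .
\end{equation}
Indeed, \eqref{Eexp} at $t=t_n$ then gives $E(u)=E(r_*)+e(0)$, which is \eqref{Eid}. Since $w\rightharpoonup r_*$ in $H^1$, \eqref{D} with $r=r_*$ gives $D\to0$.

\emph{Step 1. The parabolic scale.} We claim that $w_\tau(t,x)=\tau^{-1/4}w(\tau t,\tau^{1/2}x)$ tends to $0$ locally uniformly on $(-\infty,0]\times\R$ as $\tau\downarrow0$. We have $\|\partial_xw_\tau\|\lesssim1$ and $|w_\tau|\lesssim\tau^{1/4}|t|^{1/2}+|x|^{1/2}$. Moreover, $(i\partial_t+\partial_x^2)w_\tau\to0$ locally uniformly away from $x=0$. So every sequence $\tau\to0$ has a subsequence along which $w_\tau$ converges locally uniformly.

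The limit solves the free equation for $x\ne0$. It vanishes at $x=0$, and also at $t=0$ since $r_*(x)=o(|x|^{1/2})$. The odd extension of its restriction to either half-line is a tempered solution of the free equation on $\R$ with zero data. Hence the limit is zero, and the claim follows.

\emph{Step 2. Improved local decay.} Fix $L\ge1$, and let $R=L\tau^{-1/2}$ and $t\in[-2\tau,-\tau]$. By Step 1 and dominated convergence, $\|\jy^k\eta\|_R=o(\tau^{(1-k)/2})$ for $k=0,1,2$. Since $|\eta_y|\lesssim\lambda^{3/2}|w_x(\sigma+\lambda y)|+\tau\jy|\eta|$, it follows that
\[
\|\xi\|_R=o(\tau^{\frac12}),\qquad[\xi]_R\le C\tau+o(\tau),\qquad\|F\|_R=o(\tau^{\frac32}),
\]
where $F$ is given by \eqref{xi} and $C$ does not depend on $L$. Lemma~\ref{vir} bounds $\int\|\xi\|_\loc^2ds$ over this dyadic interval by $(C/L+o(1))\tau^{3/2}$. Since $L$ is arbitrary,
\begin{equation}\label{Th}
\int_{-\tau}^0\Theta^2\,dt=o(\tau^{\frac12}),\qquad\text{where}\quad\Theta(t)=|t|^{-\frac32}(\|\eta\|_\loc+|m|).
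\end{equation}

\emph{Step 3. Incoming and outgoing waves.} The equation of $w$ is
\[
iw_t+w_{xx}+f(w)=\Phi,\qquad\Phi=\lambda^{-2}\T_\Gamma\big(i\M Q-f(Q+\eta)+f(Q)+f(\eta)\big).
\]
The source satisfies $\int(1+x^2/t^2)|\Phi|\,dx\lesssim\Theta$ and $\|\Phi_x\|\lesssim|t|^{-3/2}\Theta$. For $t'<t''<0$ and $h=t''-t'$, we claim that
\begin{equation}\label{ker}
|\langle e^{ih\partial_x^2}\Phi_x(t'),\Phi_x(t'')\rangle|\lesssim h^{-\frac32}\Theta(t')\Theta(t'').
\end{equation}
If $h\ge t'^2$, this follows from the first bound on $\Phi$, since the kernel of $\partial_x^2e^{ih\partial_x^2}$ is $O(h^{-3/2}(1+|x-x'|^2/h))$. If $h\le t'^2$, then $|t''|\sim|t'|$ and it follows from the second bound. Let
\[
W(t)=e^{-it\partial_x^2}w(t)-r_*+i\int_t^0e^{-it'\partial_x^2}f(w)\,dt'.
\]
Then $W_t=-ie^{-it\partial_x^2}\Phi$, and $W\rightharpoonup0$ in $H^1$ as $t\uparrow0$. Also, $\|w_x-r_*'\|=\|W_x\|+o(1)$. By \eqref{ker},
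\[
\|W_x(t)\|^2\le|\langle W_x(t_0),W_x(t)\rangle|+C\int_{t_0}^t\int_t^0h^{-\frac32}\Theta(t')\Theta(t'')\,dt''dt'.
\]
The first term on the right tends to $0$. We average the second over $t\in[-2\tau,-\tau]$. By \eqref{Th}, the region $t'\ge-4\tau$ contributes at most
\[
\frac C\tau\iint_{[-4\tau,0]^2}|h|^{-\frac12}\Theta(t')\Theta(t'')\lesssim\tau^{-\frac12}\int_{-4\tau}^0\Theta^2=o(1),
\]
and the region $t'<-4\tau$ contributes at most
\[
C\int_{t_0}^{-4\tau}|t'|^{-\frac32}\Theta\,dt'\int_{-2\tau}^0\Theta\,dt''\lesssim\tau^{-\frac34}\,o(\tau^{\frac34})=o(1).
\]
Thus the average of $\|W_x\|^2$ over $[-2\tau,-\tau]$ tends to $0$. So does the average of $t^{-2}\|\eta\|_\loc^2\le|t|\Theta^2$. This proves \eqref{seq}. \qed

\section{Proof of Theorem \ref{th3}}
Let $r_*$ be as in Theorem~\ref{th3}. Define $c_e$ and $c_o$ by $r_*'(0^\pm)=c_o\pm c_e$, so that
\[
\tfrac14\|yQ\|^2\,\Omega=d_e|c_e|^2+d_o|c_o|^2 .
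\]

\begin{proposition}\label{fine}
Let $u$ be $K$-controlled on $I$, with $\|r_*\|_{H^1}\le K$ and
\[
\|w(T)-r_*\|\le K|T|,\qquad|E(u)-E(r_*)-e(T)|\le K|T|^{\frac23}.
\]
Then, on $I$, with constants depending only on $K$, $C_0$ and $r_*$,
\[
|m|\lesssim|t|^{\frac83},\qquad\frac b\lambda(t)=\frac b\lambda(T)+\Omega\,(t-T)+O(|t|^{\frac{31}{30}}).
\]
\end{proposition}

\begin{proof}
Suppose that $Y\lesssim|t|^\delta$ for some $\delta\in[\frac12,1]$, and set $\alpha=\min(\frac\delta2,\frac13)$. We use \eqref{D} with $r=r_*$. Proposition~\ref{unif} gives
\[
|e(t)-e(T)|+t^{-2}|\mu|\lesssim|t|^\delta,\qquad\|\tilde w\|\lesssim(|t|D)^{\frac12}+|t| .
\]
Integrating by parts on each half-line, we get $|\langle r_*',\tilde w_x\rangle|\lesssim\|\tilde w\|+|t|^{1/2}D$. Hence $D^2\lesssim|t|^{2\alpha}+(|t|D)^{1/2}$, and so $D\lesssim|t|^\alpha$.

Using Lemma~\ref{edge}, we define
\[
\Psi(\gamma)=\sum_{k\in\{e,o\}}\Big(\varphi_k\,\Re(c_ke^{-i\gamma})+i\psi_k\,\Im(c_ke^{-i\gamma})\Big),\qquad\zeta=\xi-\lambda^{\frac32}\Psi(\gamma).
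\]
Then $\zeta\in X$ and $\partial_\gamma\Psi=\A\Psi$. Let $t\in I\cap[-2\tau,-\tau]$ and $R=\tau^{-2/5}$. Write $\eta=e^{-i\theta}(g+h)$, where
\[
g=\lambda^{\frac12}e^{-i\gamma}\tilde w(\sigma+\lambda y),\qquad h=\lambda^{\frac12}e^{-i\gamma}r_*(\sigma+\lambda y).
\]
We have $[g]\lesssim\tau^{1+\alpha}$ and $|\theta|+\jy|\theta_y|\lesssim\tau\jy^2$. Since $r_*'$ is bounded and $\frac12$-H\"older on each half-line,
\[
\jy^{-1}|h|+|h_y|\lesssim\tau^{\frac32},\qquad|h_y-\lambda^{\frac32}\Psi_y|\lesssim\tau^{\frac32}\big(e^{-|y|}+\tau^{\frac12}\jy^{\frac12}\big).
\]
Therefore $\|\eta\|_\loc\lesssim\tau^{1+\alpha}$ and
\[
[\zeta]_R\lesssim\tau^{1+\alpha}(1+\tau R^2)+\tau^{\frac32}\big(1+\tau^{\frac12}R+\tau R^{\frac52}\big)\lesssim\tau^{1+\alpha}.
\]
By \eqref{xi},
\[
\zeta_s-\A\zeta=F-\lambda^{\frac32}\Big(\frac32\frac{\lambda_s}\lambda\Psi+(\gamma_s-1)\A\Psi\Big).
\]
By \eqref{F}, the norm $\|\cdot\|_R$ of the right side is $O(\tau^2+\tau^3R^3+\tau^{5/2}R^{3/2})=O(\tau^{9/5})$, which is $O(R^{-1}\tau^{1+\alpha})$. So Lemma~\ref{vir} bounds $\int\|\zeta\|_\loc^2ds$ over this interval by $C\tau^{7/5+2\alpha}$. Summing over dyadic intervals, we find
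\begin{equation}\label{zeta}
\int_t^T|t'|^{-3}\|\zeta\|_\loc^2\,dt'\lesssim|t|^{\frac25+2\alpha},\qquad Y\lesssim|t|^{\frac25+2\alpha}+|t| .
\end{equation}

Starting from $\delta=\frac12$, this gives $Y\lesssim|t|^{9/10}$. We repeat the argument with $\delta=\frac9{10}$, and obtain \eqref{zeta} with $\alpha=\frac13$. Thus $Y\lesssim|t|$ and $\|\eta\|_\loc\lesssim|t|^{4/3}$. By Proposition~\ref{unif}(ii), $|\mu|\lesssim|t|^{10/3}$, and so $|m|\lesssim\vartheta\lesssim|t|^{8/3}$. Lemma~\ref{mod} and \eqref{par} now give
\[
\tfrac14\|yQ\|^2(b/\lambda)_t=\lambda^{-3}\B(\eta)+O(|t|^{\frac13}).
\]
By \eqref{zeta}, the bound $\|\eta-\xi\|_\loc\lesssim t^2$ and the Cauchy--Schwarz inequality,
\[
\int_t^T\big|\lambda^{-3}\B(\eta)-\B(\Psi(\gamma))\big|\,dt'\lesssim\big(|t|\cdot|t|^{\frac{16}{15}}\big)^{\frac12}=|t|^{\frac{31}{30}}.
\]
Even and odd functions are orthogonal for $\B$. Hence, by Lemma~\ref{edge}, there is a constant $c\in\mathbb C$ such that
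\[
\B(\Psi(\gamma))=d_e|c_e|^2+d_o|c_o|^2+\Re(ce^{2i\gamma}).
\]
Finally, $\lambda^2\gamma_t=1+O(t^2)$, so an integration by parts gives $\int_t^Te^{2i\gamma}dt'=O(t^2)$. The proposition follows.
\end{proof}

Let $u$ blow up conformally at $0$ with profile $r_*$. By Section~\ref{S:nec} and \eqref{Eid}, Proposition~\ref{fine} applies with $T=0$. Together with \eqref{par}, it gives
\begin{equation}\label{fl}
\begin{gathered}
\frac b\lambda=\ell+\Omega t+O(|t|^{\frac{31}{30}}),\qquad\lambda=\ell|t|-\frac\Omega2t^2+O(|t|^{\frac{61}{30}}),\\
\gamma_t=\frac1{\ell^2t^2}+\frac\Omega{\ell^3|t|}+O(|t|^{-\frac{29}{30}}).
\end{gathered}
\end{equation}
Integrating the last relation proves \eqref{phase}.

Conversely, fix $\ell>0$ and $\gamma_0\in\R$. In \eqref{data}, we take for $b/\lambda$, $\lambda$ and $\gamma$ the values at $t=T_n$ of the expansions \eqref{fl} and \eqref{phase}, without their error terms. Since $r_*$ is Lipschitz,
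\[
\|r_n-r_*\|\lesssim|T_n|,\qquad|E(r_n)-E(r_*)|\lesssim|T_n|^{\frac23}.
\]
So Proposition~\ref{fine} applies to $u_n$ with $T=T_n$. Integrating from $T_n$, we see that the parameters of $u_n$ satisfy \eqref{fl} and \eqref{phase} uniformly in $n$. The limit obtained in Section~\ref{S:comp} therefore satisfies \eqref{asym} and \eqref{phase}, with $v=0$.

If $\Omega=0$, the choice $\ell=1$, $\gamma_0=0$ gives $u-S\to r_*$ in $L^2$. Conversely, if $u-S\to r_*$ in $L^2$, then \eqref{def} holds, and the modulated parameters satisfy $\ell=1$ and $e^{i(\gamma-1/|t|)}\to1$. By \eqref{phase}, this forces $\Omega=0$. Since $d_e$ and $d_o$ are positive, $\Omega=0$ is equivalent to $r_*'(0^\pm)=0$. \qed

\appendix
\section{Proof of Lemma \ref{edge}}

\emph{Existence.} The functions $\varphi+\psi$ and $\varphi-\psi$ solve $g''=0$ and $g''=2g$ respectively, up to coupling terms with coefficients $O(e^{-4|y|})$. By variation of constants (see \cite[Lemma A.1]{MN}), every solution satisfies, as $y\to+\infty$,
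\[
\varphi-\psi=c_0e^{\sqrt2y}+O(e^{-y}),\qquad\varphi+\psi=2(c_1y+c_2)+O(e^{-y}),
\]
and the derivatives are estimated from the equations. The solutions of a given parity form a space of dimension two, so one of them is nonzero and has $c_0=0$.

We have $\A\varphi=-i\psi$ and $\A(i\psi)=\varphi$. Since $\A$ is nilpotent on $N$, it follows that $\varphi,i\psi\in X$. Suppose that $c_1=0$. Then $\xi=\varphi\cos s-i\psi\sin s$ is a nonzero periodic solution of $\xi_s=\A\xi$ with $[\xi]$ bounded. Lemma~\ref{vir} on $[0,R^2]$ gives $R^2\lesssim R$ for all large $R$, which is absurd. (This is the absence of a threshold resonance, first proved in \cite{Pe}.) We may thus normalize $c_1=1$.

\emph{The value of $\B$.} Let $V_+=5Q^4$ and $V_-=Q^4$, and set
\[
P_0=V_+\varphi^2+V_-\psi^2-(\varphi-\psi)^2,\qquad P_1=\varphi'^2+\psi'^2 .
\]
The system gives
\[
(\varphi\varphi'+\psi\psi')'=P_1-P_0,\qquad(P_0+P_1)'=V_+'\varphi^2+V_-'\psi^2 .
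\]
By Lemma~\ref{nf}(iii), $q(\varphi)+q(i\psi)=-\int(\varphi-\psi)^2$. Hence
\[
\B(\varphi)+\B(i\psi)=\int\Big(P_0+\frac y2(P_0+P_1)'\Big)=\frac12\Big[y(P_0+P_1)-\varphi\varphi'-\psi\psi'\Big]_{-\infty}^{+\infty}=2d .
\]

\emph{Lower bounds on $d$.} Let
\[
\mathsf t=\tanh2y,\qquad\varsigma=1-\mathsf t^2=\tfrac13Q^4,\qquad\mathsf S=\partial_y+\mathsf t,\qquad P=-\partial_y^2+\varsigma .
\]
Then $\mathsf S^*\mathsf S=L_-$ and $\mathsf S\mathsf S^*=1+P=L_-+4\varsigma$. We use the conjugation identity of \cite{CGNT},
\[
\mathsf SL_+\mathsf S^*=\mathsf S^{*2}\mathsf S^2 .
\]
It is equivalent to $(1+P)^2-L_-^2=12\,\mathsf S\varsigma\mathsf S^*-4\,\mathsf S^*\varsigma\mathsf S$, and both sides of this relation equal $-8\partial_y\varsigma\partial_y+8\varsigma-8\varsigma^2-4\varsigma''$.

Since $L_+L_-\psi=\psi$, the function $h=\mathsf S^3\psi$ satisfies $\mathsf S^{*2}h=\mathsf S\psi$. Hence $\mathsf S^2\mathsf S^{*2}h=h$, that is,
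\[
P^2h+2Ph+4\,\mathsf S\varsigma\mathsf S^*h=0 .
\]
The parity of $h$ is opposite to that of $\psi$, and $h=y+3-d+O(e^{-y})$ at $+\infty$. We multiply the equation by $h$ and integrate over $[0,y_0]$. The boundary terms at $0$ vanish by parity, and $Ph$ decays exponentially. So, as $y_0\to+\infty$,
\[
h(y_0)h'(y_0)=\int_0^{y_0}\Big(h'^2+\varsigma h^2+\tfrac12(Ph)^2+2\varsigma(\mathsf S^*h)^2\Big)+o(1).
\]
We drop the last two terms of the integrand and write $h'^2=(h'-1)^2+2h'-1$. This gives
\[
3-d\le2h(0)-\mathcal P,\qquad\text{where}\quad\mathcal P=\int_0^\infty\big((h'-1)^2+\varsigma h^2\big).
\]
If $\psi$ is even, then $h(0)=0$, and so $d_e\ge3$. If $\psi$ is odd, we use $\mathsf t'=2\varsigma$ and Young's inequality to write
\begin{align*}
2h(0)&=\int_0^\infty\big(4\varsigma h-2(1-\mathsf t)(h'-1)-2(1-\mathsf t)\big)\\
&\le\mathcal P+\int_0^\infty\big(4\varsigma+(1-\mathsf t)^2-2(1-\mathsf t)\big)=\mathcal P+3\int_0^\infty\varsigma=\mathcal P+\frac32 .
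\end{align*}
Thus $d_o\ge\frac32$. \qed

\end{document}
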